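\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{\mathsf{E}}
\def\Gr{{\mathbf G}}
\def\Al{{\mathcal A}}
\def\la{\lambda}
\def\s{\sigma}
\def\re{\operatorname{Re}}

\title{On a question of A. Balog and T. Wooley}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
 Annotation.
\end{center}

{\it \small
We show that every finite set $A$ of nonzero reals splits into two parts such that the additive energy of the first and the multiplicative energy of the second are $O(|A|^{8/3-c})$, where $c>0$ is absolute. The previous exponent was $30/11$. The main step is a form of Solymosi's inequality with the additive energy in place of the sumset. It also gives the exponent $4/3$ for sums and products of two different sets, and along dense graphs.
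}

\section{Introduction}
\label{sec:introduction}

For finite sets $A,B\subset \R\setminus\{0\}$ let $A+B$ and $AB$ be the sets of pairwise sums and products. The {\it additive} and the {\it multiplicative energy} of $A$ are
$$
 \E^+(A)=|\{(a,b,c,d)\in A^4 : a+b=c+d\}|\,,\quad
 \E^\times(A)=|\{(a,b,c,d)\in A^4 : ab=cd\}|\,.
$$
Erd\H{o}s and Szemer\'edi \cite{ES} predicted that one of $A+A$, $AA$ has at least $|A|^{2-o(1)}$ elements. For real sets this was recently disproved \cite{BSSZ}, and the correct exponent is unknown. The strongest lower bounds start from an inequality of Solymosi \cite{soly}.

\begin{theorem}
For any finite set $A$ of at least two positive reals,
$$
 \E^\times(A)\ll |A+A|^2\log|A| \,.
$$
\label{t:Solymosi}
\end{theorem}

This gives the sum--product exponent $4/3$. Konyagin and Shkredov \cite{KS1} were the first to pass it, and the largest value we know of in the literature is $135/101=1.3366\ldots$, see \cite{ZWZ}.

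Both energies of a set can be of order $|A|^3$, as the union of an arithmetic and a geometric progression shows. Balog and Wooley \cite{BW} found the right way to pose the problem for energies. Call $\delta$ {\it admissible} if every finite $A\subset\R\setminus\{0\}$ has a partition $A=B\sqcup C$ with
$$
 \max\{\E^+(B),\E^\times(C)\}\le |A|^{3-\delta+o(1)} \,.
$$
Their question is how large $\delta$ can be. They proved that $2/33$ is admissible and that no $\delta>2/3$ is, and $2/3$ is the conjectured answer. The value $2/33$ was raised to $1/5$ by Konyagin and Shkredov \cite{KS2}, to $1/4$ by Rudnev, Shkredov and Stevens \cite{RSS}, and to $7/26$ by Shakan \cite{Shakan}. To our knowledge the record is due to Xue \cite{Xue}.

\begin{theorem}
The number $\delta=3/11$ is admissible.
\end{theorem}

By the Cauchy--Schwarz inequality, an admissible $\delta$ gives the sum--product exponent $1+\delta$. Thus Theorem \ref{t:Solymosi} corresponds to $\delta=1/3$, and all the results above stay well below this level. We reach it and pass it.

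\begin{theorem}
There is an absolute constant $c>0$ such that every finite set $A\subset\R\setminus\{0\}$ has a partition $A=B\sqcup C$ with
$$
 \max\{\E^+(B),\E^\times(C)\}\ll |A|^{8/3-c} \,.
$$
In particular, $\delta=1/3+c$ is admissible.
\label{t:main}
\end{theorem}

On the way we prove that Solymosi's inequality holds for energies. The sign $\lesssim$ hides a power of the logarithm.

\begin{theorem}
Every finite nonempty $A\subset\R\setminus\{0\}$ has a nonempty subset $X$ with
\begin{equation}\label{f:energy_intr}
 \E^\times(A)\lesssim \left(\frac{|X|^4}{\E^+(X)}\right)^2 \,.
\end{equation}
Moreover, for any $K\ge1$ there is a partition $A=B\sqcup C$ such that
\begin{equation}\label{f:asym}
 \E^+(B)\le |A|^3/K \qquad\mbox{and}\qquad \E^\times(C)\lesssim K^2|A|^2 \,.
\end{equation}
\label{t:energy}
\end{theorem}

Since $|X|^4/\E^+(X)\le|A+A|$, bound (\ref{f:energy_intr}) contains Theorem \ref{t:Solymosi} up to logarithms. To the same accuracy it is attained by $A=\{1,\dots,N\}$. The choice $K=|A|^{1/3}$ in (\ref{f:asym}) already shows that $1/3$ is admissible. At the end of the paper we deduce that
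$$
 |A+B|^2|AB|\gtrsim |A|^2|B|^2
$$
for two arbitrary sets, together with a version for graphs, see Corollary \ref{c:graph}.

We do not reach the conjectured value $2/3$. Our constant $c$ is effective but very small, and it does not improve the sum--product exponent of \cite{ZWZ}. Any admissible $\delta>34/101=1/3+0.0033\ldots$ would do so.

Let us describe the method. We follow the scheme by which Shkredov \cite{S_Balog} improved Balog's bound \cite{balog} for $A/A+A$. One adds the points of $A\times A$ lying on neighbouring lines through the origin, and uses the fact that different pairs of lines produce sums in disjoint sectors. If the resulting estimate is nearly tight, then $A$ is a Szemer\'edi--Trotter set with an unexpectedly good constant, and higher energies give more.

For energies the first step breaks down. A large energy means that some sums are popular, and the sums of points from neighbouring lines need not be among them. We therefore move the argument to the Fourier side. The functions with frequencies in a given sector form an algebra, so one may apply holomorphic maps to them without losing the orthogonality between sectors. In this way we replace the Fourier transform of each line by a majorant with positive real part, and then no cancellation can occur.

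Analytic majorants and cut--offs are a standard device in the theory of Hardy spaces, see the survey \cite{Kis}. The grouping of lines into bunches, and the way of exploiting the structure which it reveals, are due to Konyagin and Shkredov \cite{KS1,KS2}. We split a bunch in the spirit of the broad--narrow decomposition of Bourgain and Guth \cite{BG}.

\section{Notation}
\label{sec:definitions}

Let $\Gr$ be one of the groups $(\R,+)$, $(\R^2,+)$, $(\R\setminus\{0\},\times)$, taken with the discrete topology and written additively for the moment. Sets are identified with their indicator functions, and $*$ is convolution. For a finitely supported real function $f$ put $\widehat f(\xi)=\sum_x f(x)\xi(x)$, where $\xi$ runs over the compact dual group. Integrals and $L^p$ norms on the dual group refer to the Haar probability measure. Put
$$
 \E(f)=\sum_{x+y=z+t}f(x)f(y)f(z)f(t)=\|\widehat f\,\|_4^4\,,\qquad
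 \E(A,B)=\sum_x (A*B)^2(x)\,.
$$
Then $\E^{1/4}$ satisfies the triangle inequality, $\E$ is monotone on nonnegative functions, and $\E(A,B)=\E(A,-B)\le(\E(A)\E(B))^{1/2}$.

Our substitute for the size of the sumset is
$$
 \s(A)=\max_{\emptyset\ne X\subseteq A}\frac{|X|^4}{\E(X)}\,,\qquad \s(\emptyset)=0\,.
$$
It is monotone in $A$, and $|A|\le\s(A)\le|A+A|$. Superscripts $+$ and $\times$ specify the operation. In this notation (\ref{f:energy_intr}) says that $\E^\times(A)\lesssim\s^+(A)^2$. We also write $A_\la=\{a\in A:\la a\in A\}$, so that $\E^\times(A)=\sum_\la|A_\la|^2$.

\begin{lemma}
For any finite $A\subset\Gr$ and $Y>0$ there is a partition $A=B\sqcup C$ with $\E(B)\le|B|^4/Y$ and $\s(C)\le Y$.
\label{l:greedy}
\end{lemma}
\begin{proof}
As long as the remaining set has a nonempty subset $X$ with $\E(X)<|X|^4/Y$, move $X$ into $B$. The bound for $\E(B)$ follows from the triangle inequality.
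\end{proof}

Logarithms are binary, and the constants in $\ll$, $\gg$ are absolute. We write $U\lesssim V$ if $U\ll V\log^{C}(2+n)$ with an absolute $C$, where $n$ is the largest size of the sets given in the statement.

\section{Preliminaries}
\label{sec:preliminaries}

We use the notion of a Szemer\'edi--Trotter set from \cite{S_Balog}, with the parameter $\alpha=2$.

\begin{definition}
A finite set $X\subset\R$ has {\bf SzT--type} with constant $D$ if for all finite $B\subset\R$ and all $k\ge1$
$$
 |\{s:(X*B)(s)\ge k\}|\le D|X||B|^2k^{-3}\,.
$$
\end{definition}

The next two lemmas are known. For the first see \cite{KS2}, and for the second see \cite{S_energy,Shakan}. We include the short proofs.

\begin{lemma}
Let $Q,R\subset\R\setminus\{0\}$ and $|Q|=|R|=m$. Suppose that each element of a nonempty set $X$ has at least $t\ge1$ representations $q/r$ with $q\in Q$, $r\in R$. Then $X$ has SzT--type with a constant $D\ll m^4/(|X|t^3)$.
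\label{l:SzT}
\end{lemma}
\begin{proof}
Let $S=\{s:(X*B)(s)\ge k\}$ be nonempty. The points $(1/r,s)$, where $r\in R$, $s\in S$, and the lines $y=qx+b$, where $q\in Q$, $b\in B$, have at least $tk|S|$ incidences. By the Szemer\'edi--Trotter theorem \cite{TV},
$$
 tk|S|\ll (m^2|B||S|)^{2/3}+m|B|+m|S|\,.
$$
We need $|S|\ll m^4|B|^2/(tk)^3$. This is immediate if the first term dominates. If the second does, use $(tk)^2\le m^3|B|$, which follows from $t\le m$, $k\le|B|$ and $tk\le t|X|\le m^2$. If the third does, then $tk\ll m$, and we use $|S|\le|X||B|/k\le m^2|B|/(tk)$.
\end{proof}

\begin{lemma}
If $X$ has SzT--type with constant $D$, then $\E^+(X)\lesssim D^{7/13}|X|^{32/13}$.
\label{l:higher}
\end{lemma}
\begin{proof}
Put $n=|X|$, $E=\E^+(X)$, $r=X*(-X)$ and $Z_t=\{x:t\le r(x)<2t\}$. The definition and the Cauchy--Schwarz inequality give
$$
 |Z_t|\le Dn^3t^{-3}\,,\qquad \sum_x r^3(x)\lesssim Dn^3\,,\qquad \E^+(X,B)\lesssim D^{1/2}n|B|^{3/2}\,.
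$$
Choose $\Delta$ such that $Z=Z_\Delta$ satisfies $\Delta^2|Z|\gtrsim E$. Then $\Delta\lesssim Dn^3/E$.

Consider the matrices $\mathsf U=(Z(a-b))$ and $\mathsf M=(r(a-b))$, where $a,b\in X$. The first is symmetric and has a nonnegative unit eigenvector $e$ with an eigenvalue $\mu\ge\Delta|Z|/n$. The second is positive semidefinite and dominates $\Delta\mathsf U$ entrywise. Hence
$$
 \Delta\mu^3\le\mu^2\langle\mathsf Me,e\rangle\le\operatorname{tr}(\mathsf U^2\mathsf M)
 =\sum_{x,y\in Z}r(x-y)\,|X\cap(X+x)\cap(X+y)|\,.
$$
The squares of the last factor sum to at most $\sum r^3$. Therefore
\begin{equation}\label{f:eigen}
 \Delta^8|Z|^6\lesssim Dn^9\sum_{x,y\in Z}r^2(x-y)\,.
\end{equation}
The number $n_t$ of pairs $x,y\in Z$ with $x-y\in Z_t$ satisfies
\begin{align*}
 n_t&\le t^{-1}\E^+(X,Z)\lesssim t^{-1}D^{1/2}n|Z|^{3/2}\,,\\
 n_t&\le\Delta^{-1}\bigl(\E^+(X,Z)\E^+(X,Z_t)\bigr)^{1/2}\lesssim t^{-9/4}\Delta^{-1}D^{5/4}n^{13/4}|Z|^{3/4}\,.
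\end{align*}
The geometric mean with weights $1/5$, $4/5$ gives $t^2n_t\lesssim D^{11/10}n^{14/5}|Z|^{9/10}\Delta^{-4/5}$. Summing over dyadic $t$ in (\ref{f:eigen}), we get $E^{51/10}\lesssim D^{21/10}n^{59/5}\Delta^{7/5}$. By the bound for $\Delta$, this implies $E^{13/2}\lesssim D^{7/2}n^{16}$.
\end{proof}

If $A+A$ is small, then every subset of $A\times A$ has a small sumset. The following lemma is the counterpart of this fact for $\s^+$.

\begin{lemma}
Let $A\subset\R$, $|A|=N\ge1$ and $\s=\s^+(A)$. There are $A'\subseteq A$ with $|A'|\ge N/2$ and a function $\Phi\ge0$ on the dual of $\R^2$ such that
$$
 \|\Phi\|_{4/3}\lesssim\s^{1/2}\,,\qquad \|\Phi\|_1\lesssim\s/N\,,\qquad
 |P|\le\int|\widehat P|\,\Phi\quad\mbox{for all }P\subseteq A'\times A'\,.
$$
In particular, $|P|^4\lesssim\s^2\,\E^+(P)$ for all such $P$.
\label{l:dual}
\end{lemma}
\begin{proof}
Any probability measure $\nu$ on $A$ has a level set $X=\{t<\nu\le2t\}$ with $t|X|\gtrsim1$, and $\E^+(\nu)\ge t^4\E^+(X)$. So there is $\s_1\lesssim\s$ such that $\E^+(\nu)\ge1/\s_1$ for all $\nu$. Put $s=N/(4\s_1)$. Let $\nu$ minimize $\E^+(\nu)+s\|\nu\|_2^2$, and let $v\ge1/\s_1$ be the minimum. Put
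$$
 \psi(x)=\sum_{b+c-d=x}\nu(b)\nu(c)\nu(d)\,.
$$
Differentiating in the direction of the point mass at $a\in A$, we obtain
$$
 4\psi(a)+2s\nu(a)\ge4\E^+(\nu)+2s\|\nu\|_2^2\ge2v\,.
$$
The set $A'=\{a\in A:\nu(a)\le2/N\}$ has at least $N/2$ elements, and $s\nu\le v/2$ on it. Hence $\varphi=4\psi/v$ is at least $1$ on $A'$. Since $|\widehat\psi|=|\widehat\nu|^3$, we have
$$
 \|\widehat\varphi\|_{4/3}=\frac4v\,\E^+(\nu)^{3/4}\le4\s_1^{1/4}\,,\qquad
 \|\widehat\varphi\|_1\le\frac4v\,\|\nu\|_2\,\E^+(\nu)^{1/2}\le4s^{-1/2}\,.
$$
Take $\Phi(\xi,\eta)=|\widehat\varphi(\xi)\widehat\varphi(\eta)|$ and apply Parseval's identity to the sum $\sum_{(a,b)\in P}\varphi(a)\varphi(b)\ge|P|$. The last claim follows by H\"older's inequality.
\end{proof}

Now we turn to functions on the dual of $\R^2$. A {\it sector} is a set
$$
 \Lambda=\{(x,y):x\ge0,\ \alpha x\le y\le\beta x\}\,,\qquad 0<\alpha\le\beta\,,
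$$
and it is a {\it ray} if $\alpha=\beta$. Let $\Al(\Lambda)$ be the uniform closure of the trigonometric polynomials with frequencies in $\Lambda$. As $0\in\Lambda$ and $\Lambda+\Lambda\subseteq\Lambda$, this is an algebra containing the constants. We need three of its properties.

\begin{itemize}
\item[(A1)] If $u\in\Al(\Lambda)$ and $\re u>0$, then the principal power $u^\gamma$ belongs to $\Al(\Lambda)$ for any real $\gamma$. Indeed, the range of $u$ is compact, so it lies in a closed disc inside the right half--plane, and on this disc the power is a uniform limit of polynomials.
\item[(A2)] Let $u\in\Al(\Lambda)$, $u'\in\Al(\Lambda')$ and $\Lambda\cap\Lambda'=\{0\}$. Then $u-\int u$ and $u'-\int u'$ are orthogonal.
\item[(A3)] If, in addition, $\Lambda$ and $\Lambda'$ are rays, then $\int|u||u'|=\|u\|_1\|u'\|_1$. Indeed, $|u|$ is a uniform limit of polynomials in $u,\overline u$, so its frequencies lie on the line containing $\Lambda$. The same holds for $|u'|$ and $\Lambda'$, and the two lines meet only at zero.
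\end{itemize}

We use M.~Riesz's theorem in the following form, cf.\ \cite[Section 8.7]{Rudin}.

\begin{theorem}
Let $H\subset\R^2$ be an open or closed half--plane with zero on its boundary, and let $1<p<\infty$. The operator which deletes all frequencies outside $H$ has norm $O(p^2/(p-1))$ on $L^p$.
\label{t:Riesz}
\end{theorem}

This follows from the classical theorem on the circle, with the same constant. Given a polynomial $\sum_x c_x\xi(x)$, take a homomorphism $h$ from the group generated by its frequencies to $\Z$ which has, at each frequency, the same sign as the linear form defining $H$. It exists because a solvable homogeneous system of linear equations and strict inequalities with integer coefficients has an integer solution. Now apply the classical theorem to $\theta\mapsto\sum_x c_x\xi(x)e^{ih(x)\theta}$ and integrate over $\xi$.

The next lemma is a standard interpolation, cf.\ \cite{TVV}.

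\begin{lemma}
Let $\Lambda_1,\dots,\Lambda_R$ be sectors which pairwise meet only at zero. If $g_j\in\Al(\Lambda_j)$ and $\int g_j=0$, then
$$
 \Bigl\|\sum_j g_j\Bigr\|_4^4\ll R^2(\log 2R)^{12}\sum_j\|g_j\|_4^4\,.
$$
\label{l:flat}
\end{lemma}
\begin{proof}
Put $q=4+\log R$. The set $\Lambda_j\setminus\{0\}$ is an intersection of three half--planes, so the projection $S_j$ onto these frequencies has norm $O(q^3)$ on $L^q$. The operator $(g_j)\mapsto\sum_jS_jg_j$ has norm at most $1$ from $\ell^2(L^2)$ to $L^2$, and norm $O(q^3R^{1-1/q})$ from $\ell^q(L^q)$ to $L^q$. By the Riesz--Thorin theorem its norm from $\ell^4(L^4)$ to $L^4$ is $O(q^3R^{(q-1)/(2q-4)})=O(q^3R^{1/2})$.
\end{proof}

\section{The proof of the main results}
\label{sec:proof}

Everything rests on a bound for the additive energy of a planar set lying on few rays. Part (a) replaces the count along neighbouring lines. Part (b) shows that this count can be tight only if the sets on the rays have additive structure.

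\begin{proposition}
Let $0<\la_1<\dots<\la_J$, and let $X_1,\dots,X_J$ be sets of positive reals of size at most $\tau$, where $\tau\ge1$. Put $P_i=\{(x,\la_ix):x\in X_i\}$ and $P=\bigcup_iP_i$. Let $\lesssim$ hide powers of $\log(4J\tau)$.

{\rm(a)} One has $\widehat P=g_1+g_2$, where $\|g_1\|_\infty\lesssim\tau$ and $\|g_2\|_4^4\lesssim J^3\tau^2$.

{\rm(b)} If $1\le K\le J$ and $\E^+(X_i)\le\tau^3/K$ for all $i$, then
$$
 \E^+(P)\lesssim K^{-1/8}J^3\tau^2+K^{1/2}J\tau^3\,.
$$
\label{p:rays}
\end{proposition}
\begin{proof}
Adding empty sets, we may assume that $J\ge2$ is a power of two. Put $l=\log(4J\tau)$, $f_i=\widehat{P_i}$ and $f=\sum_if_i$, so that $\|f\|_2^2\le J\tau$. Let $\Lambda_i$ be the ray of slope $\la_i$. We shall use the following simple fact: if $|g|\le a+h$, where $a\ge0$ is a constant and $h\ge0$, then
\begin{equation}\label{f:simple}
 \|g\|_4^4\le4a^2\|g\|_2^2+16\|h\|_4^4\,.
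\end{equation}

{\it Step 1: majorants.} Let
$$
 \Omega=\Bigl\{\zeta\ne0:\ |\arg\zeta|\le\frac\pi2\Bigl(1-\frac1l\Bigr)\Bigr\}\,.
$$
This set is closed under sums, positive multiples and geometric means, and $|\zeta|\le l\re\zeta$ on it. We construct $z_i\in\Al(\Lambda_i)$ with values in $\Omega$ such that
\begin{equation}\label{f:majorant}
 w_i:=\re z_i\ge|f_i|^2\,,\qquad \|z_i\|_1\lesssim\tau\,,\qquad \|z_i\|_\infty\lesssim\tau^2\,.
\end{equation}
The real polynomial $1+|f_i|^2$ has frequencies in $\Lambda_i\cup(-\Lambda_i)$. Let $u$ be its constant term plus twice its part with frequencies in $\Lambda_i\setminus\{0\}$. Then $\re u=1+|f_i|^2$. The coefficients of $u$ are nonnegative and sum to $1+|X_i|^2$, so $1\le|u|\le2\tau^2$. Note that $(2\tau^2)^{1/l}\le4$. By Theorem \ref{t:Riesz} with $p=1+1/l$,
$$
 \|u\|_1\le\|u\|_p\ll l\,\bigl\|1+|f_i|^2\bigr\|_p\ll l\tau\,.
$$
Put $z_i=4l\,u^{1-1/l}$. This function lies in $\Al(\Lambda_i)$ by (A1), takes values in $\Omega$, and satisfies $l|u|\le|z_i|\le4l|u|$. Hence (\ref{f:majorant}) holds.

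{\it Step 2: neighbouring sectors.} Below $I$ denotes a dyadic subinterval of $\{1,\dots,J\}$. Let $\Lambda_I$ be the sector spanned by the rays $\Lambda_i$, $i\in I$, and let $f_I$, $z_I$, $w_I$ be the sums of $f_i$, $z_i$, $w_i$ over $i\in I$. If $|I|\ge2$ and $I'$, $I''$ are the halves of $I$, put
$$
 v_I=z_{I'}^{1/2}z_{I''}^{1/2}\in\Al(\Lambda_I)\,.
$$
This function takes values in $\Omega$. Using also (A3) and (\ref{f:majorant}), we get
\begin{equation}\label{f:v}
 (w_{I'}w_{I''})^{1/2}\le l\re v_I\,,\qquad
 \|v_I\|_2^2\le\sum_{i\in I',\,j\in I''}\|z_i\|_1\|z_j\|_1\lesssim(|I|\tau)^2\,.
\end{equation}
The sectors of different intervals of the same length $k$ meet only at zero. So, by (A2), the function $G_k=\sum_{|I|=k}(v_I-\int v_I)$ satisfies
\begin{equation}\label{f:G}
 \|G_k\|_2^2\lesssim Jk\tau^2\,,\qquad \sum_{|I|=k}\re v_I\lesssim J\tau+|G_k|\,.
\end{equation}

Let $M\le J$ be a power of two. For $|I|\ge M$ let $m_I$ be the pointwise maximum of $w_{I_1}^{1/2}$ over the dyadic intervals $I_1\subseteq I$ of length $M$. If $|I|>M$, then
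$$
 m_{I'}+m_{I''}-m_I=\min\{m_{I'},m_{I''}\}\le(w_{I'}w_{I''})^{1/4}\lesssim(\re v_I)^{1/2}\,.
$$
Sum this over all $I$ with $|I|>M$. The left side telescopes, and $m_{\{1,\dots,J\}}\lesssim M^{1/2}\tau$ by (\ref{f:majorant}). On the right side apply the Cauchy--Schwarz inequality and (\ref{f:G}) to the $J/k$ intervals of each length $k$. We arrive at
\begin{equation}\label{f:tournament}
 \sum_{|I|=M}w_I^{1/2}\lesssim M^{1/2}\tau+J(\tau/M)^{1/2}+h_M\,,\qquad
 \|h_M\|_4^4\lesssim J^3\tau^2/M\,,
\end{equation}
where $h_M=\sum_k(J|G_k|/k)^{1/2}$ and $k$ runs over the powers of two in $(M,J]$.

For $M=1$ this gives $|f|\le l^C(\tau+J\tau^{1/2}+h_1)$ with an absolute $C$. Let $g_1$ be the restriction of $f$ to the set where $|f|\le2l^C\tau$, and let $g_2=f-g_1$. Then $|g_2|\lesssim J\tau^{1/2}+h_1$ and $\|g_2\|_2^2\le J\tau$. Now (a) follows from (\ref{f:simple}).

{\it Step 3: bunches.} To prove (b), let $M$ be the least power of two with $M\ge\max\{2,K^{3/8}\}$. Then $M\le J$. Fix $I$ of length $M$, write $w=w_I$, and put
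$$
 F=f_I^2-\sum_{i\in I}f_i^2=\sum_{i,j\in I,\ i\ne j}f_if_j\,.
$$
The number $\|F\|_2^2$ counts the solutions of $p_1+p_2=p_3+p_4$ in $P_i\times P_j\times P_k\times P_m$, over all indices from $I$ with $i\ne j$ and $k\ne m$. If $\{i,j\}=\{k,m\}$, there are at most $\tau^2$ solutions. Otherwise we may assume that $m\notin\{i,j,k\}$. A solution is then determined by the abscissae of $p_1,p_2,p_3$, which satisfy
$$
 (\la_i-\la_m)x_1+(\la_j-\la_m)x_2=(\la_k-\la_m)x_3\,.
$$
The coefficients are nonzero, so by the Cauchy--Schwarz inequality there are at most $\tau^{1/2}(\E^+(X_i)\E^+(X_j))^{1/4}\le\tau^2K^{-1/2}$ such triples. Thus
\begin{equation}\label{f:F}
 |f_I|\le w^{1/2}+|F|^{1/2}\,,\qquad
 \|F\|_2^2\le2M^2\tau^2+M^4\tau^2K^{-1/2}\ll M^{8/3}\tau^2\,.
\end{equation}

Let $V$ be the sum of $v_{I_1}$ over all dyadic $I_1\subseteq I$ with $|I_1|\ge2$, and put $W=\re V$. By (\ref{f:v}) and the triangle inequality, $\|W\|_2\lesssim M\tau$. Every pair $i<j$ from $I$ is separated by the halves of exactly one $I_1$, whence
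$$
 l^2W^2\ge\sum_{i<j}w_iw_j=\frac12\sum_iw_i(w-w_i)\ge\frac w2\Bigl(w-\max_{i\in I}w_i\Bigr)\,.
$$
In the sum $\sum_{i\in I}w_i^{1/2}$ set the largest term aside and apply the Cauchy--Schwarz inequality to the others. This gives a second bound,
\begin{equation}\label{f:second}
 |f_I|\lesssim w^{1/2}+M^{1/2}Ww^{-1/2}\,.
\end{equation}

Put $\kappa=M^{-1/3}$ and $\chi_I=V/(V+\kappa z_I)$. By (A1) we have $\chi_I\in\Al(\Lambda_I)$. Since $V$ and $z_I$ take values in $\Omega$,
$$
 |\chi_I|\le\frac{lW}{W+\kappa w}\,,\qquad |1-\chi_I|\le\frac{l\kappa w}{W+\kappa w}\,.
$$
Combining the first of these with (\ref{f:F}) and the second with (\ref{f:second}), we obtain
\begin{equation}\label{f:split}
 |f_I\chi_I|\lesssim|F|^{1/2}+(W/\kappa)^{1/2}\,,\qquad
 |f_I(1-\chi_I)|\lesssim M^{1/6}w_I^{1/2}\,.
\end{equation}
In particular, $\|f_I\chi_I\|_4^4\lesssim M^{8/3}\tau^2$. The function $f_I\chi_I$ belongs to $\Al(\Lambda_I)$, and it has mean zero because all its frequencies have positive abscissa. By Lemma \ref{l:flat} with $R=J/M$,
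$$
 \Bigl\|\sum_{|I|=M}f_I\chi_I\Bigr\|_4^4\lesssim(J/M)^3M^{8/3}\tau^2=M^{-1/3}J^3\tau^2\,.
$$
The sum of the functions $f_I(1-\chi_I)$ is bounded by (\ref{f:split}) and (\ref{f:tournament}). Altogether, for some $h\ge0$,
$$
 |f|\lesssim M^{2/3}\tau+M^{-1/3}J\tau^{1/2}+h\,,\qquad \|h\|_4^4\lesssim M^{-1/3}J^3\tau^2\,.
$$
Now (\ref{f:simple}) gives $\|f\|_4^4\lesssim M^{4/3}J\tau^3+M^{-1/3}J^3\tau^2$, which is (b).
\end{proof}

We can now prove the energy form of Solymosi's inequality.

\begin{proof}[Proof of Theorem \ref{t:energy}]
Put $N=|A|$ and $\s=\s^+(A)$. By the triangle inequality we may treat the positive and the negative elements separately, so assume that $A\subset(0,\infty)$. Take $A'$ and $\Phi$ from Lemma \ref{l:dual}. By dyadic pigeonholing there are $\tau\le2N$ and $J$ ratios $\la$ with $\tau/2<|A'_\la|\le\tau$ such that $\E^\times(A')\lesssim J\tau^2$. Let $P$ be the part of $A'\times A'$ lying on the corresponding rays. By Proposition \ref{p:rays}(a) and H\"older's inequality,
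$$
 J\tau/2\le|P|\le\int|\widehat P|\,\Phi\lesssim\tau\s/N+(J^3\tau^2)^{1/4}\s^{1/2}\,.
$$
If the second term dominates, then $J\tau^2\lesssim\s^2$. If the first does, then $J\lesssim\s/N$, and again $J\tau^2\lesssim\s N\le\s^2$. Thus $\E^\times(A')\lesssim\s^2$.

Repeating the argument with $A\setminus A'$, we split $A$ into $O(\log 2N)$ sets, each of multiplicative energy $\lesssim\s^2$. The triangle inequality gives
\begin{equation}\label{f:energy}
 \E^\times(A)\lesssim\s^+(A)^2\,,
\end{equation}
which is (\ref{f:energy_intr}). To obtain (\ref{f:asym}), use Lemma \ref{l:greedy} for addition with $Y=KN$ and apply (\ref{f:energy}) to $C$.
\end{proof}

\begin{remark}
\rm Proposition \ref{p:rays}(a) is sharp for all $J$ and $\tau$, up to logarithms. Take $J$ primitive integer vectors with positive coordinates of size $O(J^{1/2})$, and let $P$ consist of their first $\tau$ multiples. Then $|\widehat P|\gg J\tau$ on a set of measure $\gg(J\tau^2)^{-1}$.
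\end{remark}

Inequality (\ref{f:energy}) implies that $\s^+(A)^2\s^\times(A)\gtrsim|A|^4$. We now show that this cannot be tight when the two quantities are comparable.

\begin{theorem}
There is an absolute $c>0$ such that for any finite $A\subset\R\setminus\{0\}$
$$
 \max\{\s^+(A),\s^\times(A)\}\gg|A|^{4/3+c}\,.
$$
\label{t:sigma}
\end{theorem}
\begin{proof}
Denote the maximum by $\s$. Pass to at least half of $A$ on which the sign is constant, make it positive, and then pass to the subset given by Lemma \ref{l:dual}. Call the resulting set $A$ again, and put
$$
 N=|A|\,,\qquad L=\max\{\log N,\ \s N^{-4/3}\}\,.
$$
It suffices to get a contradiction when $N$ is large and $L\le N^c$, where $c$ is small enough. We write $U\lessapprox V$ if $U\le L^CV$ with an absolute $C$ not depending on $c$, and $U\approx V$ if also $V\lessapprox U$. For all $X\subseteq A$ and $P\subseteq A\times A$ we have
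\begin{equation}\label{f:lower}
 \E^+(X),\ \E^\times(X)\gtrapprox|X|^4N^{-4/3}\,,\qquad \E^+(P)\gtrapprox|P|^4N^{-8/3}\,.
\end{equation}
Together with (\ref{f:energy}) this gives $\E^\times(A)\approx N^{8/3}$. For $\Gamma\subseteq A\times A$ put $\Gamma_\la=\{a:(a,\la a)\in\Gamma\}$.

\smallskip
{\it Claim. If $\sum_\la|\Gamma_\la|^2\gtrapprox N^{8/3}$, then there are a set $T$ and subsets $C_\la\subseteq\Gamma_\la$, $\la\in T$, such that}
\begin{equation}\label{f:claim}
 |T|\approx N^{4/3}\,,\qquad |C_\la|\approx N^{2/3}\,,\qquad \E^\times(C_\la)\lessapprox N^{4/3}\,.
\end{equation}

Indeed, choose $\tau\le2N$ and $J$ ratios $\la$ with $\tau/2<|\Gamma_\la|\le\tau$ so that $J\tau^2\gtrapprox N^{8/3}$. Then $J\gtrapprox N^{2/3}$. Let $K=L^{C_1}$, where the absolute constant $C_1$ will be fixed in a moment. By (\ref{f:asym}), for each of these ratios we have
$$
 \Gamma_\la=B_\la\sqcup C_\la\,,\qquad \E^+(B_\la)\le\tau^3/K\,,\qquad \E^\times(C_\la)\lesssim K^2\tau^2\,.
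$$
Let $P$ consist of the points $(a,\la a)$ with $a\in B_\la$. If $c$ is small in terms of $C_1$, then $K\le J$ and $K^{5/8}\tau\le J^2$. So Proposition \ref{p:rays}(b) applies, and its first term dominates. By (\ref{f:lower}),
$$
 |P|^4\lessapprox N^{8/3}K^{-1/8}J^3\tau^2\lessapprox K^{-1/8}(J\tau)^4\,.
$$
The powers of $L$ hidden here do not depend on $C_1$, so we can fix $C_1$ to ensure that $|P|\le J\tau/8$. Then at least $J/2$ of our ratios have $|B_\la|\le\tau/4$, and hence $|C_\la|\ge\tau/4$. Let $T$ be the set of these ratios. Applying (\ref{f:lower}) to $C_\la$, we get $\tau^4N^{-4/3}\lessapprox\tau^2$, that is, $\tau\lessapprox N^{2/3}$. Since $J\tau\le2N^2$ and $J\tau^2\gtrapprox N^{8/3}$, it follows that $\tau\approx N^{2/3}$ and $J\approx N^{4/3}$. The claim is proved.

\smallskip
We use the claim twice. For $\Gamma=A\times A$ it gives a set $T_0$ with $|T_0|\approx N^{4/3}$ and $\sum_{\la\in T_0}|A_\la|\gtrapprox N^2$. For $y\in A$ put $Y_y=A\cap yT_0$, so that $\sum_y|Y_y|\gtrapprox N^2$. Let $m(a,b)\le N$ be the number of $y\in A$ with $a,b\in Y_y$. By (\ref{f:lower}) and H\"older's inequality,
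$$
 \sum_{a,b\in A}m(a,b)|A_{b/a}|\ge\sum_y\E^\times(Y_y)\gtrapprox N^{-4/3}\sum_y|Y_y|^4\gtrapprox N^{11/3}\,.
$$
On the other hand, $\sum_{a,b}|A_{b/a}|=\E^\times(A)\lessapprox N^{8/3}$. Hence, for a suitable absolute $C_2$, the set $\Gamma=\{(a,b):m(a,b)\ge NL^{-C_2}\}$ satisfies $\sum_\la|\Gamma_\la||A_\la|\gtrapprox N^{8/3}$. By the Cauchy--Schwarz inequality, $\sum_\la|\Gamma_\la|^2\gtrapprox N^{8/3}$. Let $T$ and $C_\la$ be given by the claim for this $\Gamma$.

The next step is a version of the Katz--Koester inclusion \cite{kk}. Fix $\la\in T$. By the definition of $\Gamma$ there are $\gtrapprox N^{5/3}$ pairs $(a,y)\in C_\la\times A$ with $a/y\in T_0\cap\la^{-1}T_0$. Also, by (\ref{f:claim}),
$$
 \E^\times(C_\la,A)\le\bigl(\E^\times(C_\la)\E^\times(A)\bigr)^{1/2}\lessapprox N^2\,.
$$
So these pairs determine $\gtrapprox N^{10/3}/N^2=N^{4/3}$ distinct ratios $a/y$. In other words, every $\la\in T$ has $\gtrapprox N^{4/3}$ representations as a ratio of two elements of $T_0$.

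Since $\sum_{\la\in T}|A_\la|\gtrapprox N^2$, there is $a\in A$ for which $X=A\cap aT$ has size $\approx N$. By Lemma \ref{l:SzT} with $Q=aT_0$ and $R=T_0$, the set $X$ has SzT--type with a constant
$$
 D\lessapprox N^{16/3}\cdot N^{-1}\cdot N^{-4}=N^{1/3}\,.
$$
Lemma \ref{l:higher} and (\ref{f:lower}) now give
$$
 N^{8/3}\lessapprox\E^+(X)\lessapprox N^{7/39+32/13}=N^{8/3-1/39}\,.
$$
This is impossible if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $N=|A|$ and $Y=\varepsilon N^{4/3+c}$, where $c$ is from Theorem \ref{t:sigma} and $\varepsilon>0$ is a small absolute constant. Apply Lemma \ref{l:greedy} to $A$ for addition, and then to the remaining set for multiplication. We obtain a partition $A=B_1\sqcup C_1\sqcup A_1$ with
$$
 \E^+(B_1),\ \E^\times(C_1)\le\varepsilon^{-1}N^{8/3-c}\,,\qquad \s^+(A_1),\ \s^\times(A_1)\le Y\,.
$$
Theorem \ref{t:sigma} forces $|A_1|\le N/2$ if $\varepsilon$ is small. Repeat the construction with $A_1$, and continue until nothing remains. Put $B=\bigcup_jB_j$ and $C=\bigcup_jC_j$. The bounds for the pieces decrease geometrically, so the triangle inequality finishes the proof.
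\end{proof}

We end with two different sets. For $G\subseteq A\times B$ let $A+_GB$ and $A\cdot_GB$ be the sets of sums and products of the pairs from $G$. Such restricted sums and products were studied by Alon, Ruzsa and Solymosi \cite{ARS}.

\begin{corollary}
Let $A,B\subset\R\setminus\{0\}$ be finite nonempty sets and $G\subseteq A\times B$. Then
$$
 |A+_GB|^2\,|A\cdot_GB|\gtrsim\frac{|G|^6}{|A|^4|B|^4}\,.
$$
In particular, $|A+B|^2|AB|\gtrsim|A|^2|B|^2$.
\label{c:graph}
\end{corollary}
\begin{proof}
Let $k$ be the least integer with $2^k\ge|A|^2$, so that $\s^+(A)\le2^k$. Apply Lemma \ref{l:greedy} for addition with $Y=2^{k-1},2^{k-2},\dots,1/2$ in turn, each time to the remaining set. This splits $A$ into $O(\log2|A|)$ pieces. The piece $A'$ removed at level $Y$ has $\E^+(A')\le|A|^4/Y$ and $\s^+(A')\le2Y$. By (\ref{f:energy}),
$$
 \E^+(A')^2\,\E^\times(A')\lesssim|A|^8\,.
$$
Split $B$ in the same way, and choose pieces $A'$, $B'$ with $|G\cap(A'\times B')|\gtrsim|G|$. The Cauchy--Schwarz inequality gives
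$$
 |G|^2\lesssim|A+_GB|\bigl(\E^+(A')\E^+(B')\bigr)^{1/2}\,,\qquad
 |G|^2\lesssim|A\cdot_GB|\bigl(\E^\times(A')\E^\times(B')\bigr)^{1/2}\,.
$$
It remains to multiply the square of the first bound by the second.
\end{proof}

\end{document}
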